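\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mtheorem}{Moore's Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lev}[2]{\operatorname{I}_{#1}(#2)}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\conseq}[2]{\langle #1\rangle_{#2}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\setm}{\setminus}
\newcommand{\subs}{\subseteq}

\begin{document}

\title{Forcing axioms and thin-very tall scattered spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Proper Forcing Axiom implies that no locally compact scattered space has
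width $\omega$ and height $\omega_2$. Moreover, if a measurable cardinal is
L\'evy collapsed to $\kappa^{++}$, then no $\kappa^+$-c.c.\ poset adds such a
space of width $\kappa$ and height $\kappa^{++}$. So Martin's Axiom does not
imply that a thin-very tall space exists, however large the continuum is.
\end{abstract}

\maketitle

\section{Introduction}

By an \emph{LCS space} we mean a locally compact scattered Hausdorff space.
The Cantor--Bendixson levels of such a space $X$ are written $\lev\alpha X$,
and $\lev{<\alpha}X=\bigcup_{\beta<\alpha}\lev\beta X$. The sizes of the
infinite levels, listed in order, form the \emph{cardinal sequence} of $X$. As
in \cite{MS}, $\mc C(\delta)$ is the class of the cardinal sequences of length
$\delta$, and $\conseq\kappa\delta$ is the sequence of length $\delta$ all of
whose terms are $\kappa$. An LCS space with cardinal sequence
$\conseq\omega{\omega_2}$ is called \emph{thin-very tall}. By Stone duality,
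everything below can be restated for superatomic Boolean algebras.

In \cite{JW} Juh\'asz and Weiss proved in ZFC that
$\conseq\omega\delta\in\mc C(\delta)$ for all $\delta<\omega_2$. Under CH there
is no thin-very tall space. In \cite{Ju} Just showed that there is none after
adding Cohen reals to a model of CH. His theorem was strengthened in \cite{JSS}
and \cite{JSSS}, and Kunen \cite{Ku} obtained the corresponding result for
random reals.

In \cite{BS} Baumgartner and Shelah showed that thin-very tall spaces
consistently exist. They first add a so-called $\Delta$-function on $\omega_2$,
and then use it to define a c.c.c.\ poset which adds the space. Todorcevic
derived a $\Delta$-function from $\square_{\omega_1}$ (see \cite{T}). Hence
there is a thin-very tall space in every model of
$\mathrm{MA}+2^\omega>\omega_2+\square_{\omega_1}$.

For uncountable $\kappa=\kappa^{<\kappa}$ and $\delta<\kappa^{++}$, the sequence
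$\conseq\kappa\delta$ was realized in \cite{M}, and a large class of
non-constant sequences of length $\delta$ was realized by Mart\'{\i}nez and
Soukup in \cite{MS}. In both papers the space is added by a $\kappa^+$-c.c.\
poset. In \cite{MW} Mota and Weiss reached $\delta=\kappa^{++}$ by forcing with
models as side conditions.

These results leave two basic questions. Do forcing axioms decide whether a
thin-very tall space exists? Is the preparatory step of Baumgartner and Shelah
really needed, or can such a space always be added by some c.c.c.\ poset? The
absence of $\Delta$-functions only rules out one particular poset, and the
non-existence proofs quoted above concern models in which
$\mathrm{MA}_{\omega_1}$ fails. As far as we know, neither question has been
answered before. We answer both.

\begin{theorem}\label{tm:pfa}
Assume PFA. Then $\conseq\omega\delta\in\mc C(\delta)$ iff $\delta<\omega_2$.
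In particular, there is no thin-very tall space.
\end{theorem}

\begin{theorem}\label{tm:ma}
If a measurable cardinal is consistent, then it is consistent that MA holds,
$2^\omega$ is arbitrarily large, and there is no thin-very tall space.
\end{theorem}

Some large cardinal is necessary in Theorem \ref{tm:ma}. Indeed, if
$2^\omega>\omega_2$ in such a model, then $\square_{\omega_1}$ fails there, and
so $\omega_2$ is Mahlo in $L$ by \cite{Je}. We do not determine the exact
consistency strength.

Our proofs only need the levels to be small along a closed set of ordinals.

\begin{definition}\label{df:narrow}
An LCS space $X$ is \emph{$(\kappa,\lambda)$-narrow} iff there is a strictly
increasing continuous sequence of ordinals $\seq{\delta_\alpha:\alpha<\lambda}$
such that $0<|\lev{\delta_\alpha}X|\le\kappa$ for all $\alpha<\lambda$.
\end{definition}

Moore \cite{Mo} proved that PFA implies the Mapping Reflection Principle (MRP),
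which is stated in Section \ref{sc:mrp}. So Theorem \ref{tm:pfa} is a
consequence of \cite{JW} and of the next result.

\begin{theorem}\label{tm:mrp}
MRP implies that there is no $(\omega,\omega_2)$-narrow LCS space.
\end{theorem}

Theorem \ref{tm:ma} comes from a result which holds for every width.

\begin{definition}\label{df:family}
Let $\kappa$ be an infinite cardinal, and let
$S=\{\beta<\kappa^{++}:\cf(\beta)=\kappa^+\}$. A non-empty family $\mc Q$ of
unbounded subsets of $S$ is a \emph{closed normal family on $\kappa^{++}$} iff
\begin{enumerate}[(Q1)]
\item the intersection of any decreasing sequence of members of $\mc Q$ of
length less than $\kappa^+$ belongs to $\mc Q$;
\item if $T\in\mc Q$, $f:T\to\kappa^{++}$, and $f(\eta)<\eta$ for all large
enough $\eta\in T$, then $f$ is constant on some $T'\in\mc Q$ with $T'\subs T$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{tm:cc}
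Let $\kappa$ be an infinite cardinal. Assume that $2^\kappa=\kappa^+$ and that
there is a closed normal family on $\kappa^{++}$. If $\mc P$ is any
$\kappa^+$-c.c.\ poset, then in $V^{\mc P}$ there is no
$(\kappa,\kappa^{++})$-narrow LCS space.
\end{theorem}

The following proposition is a form of a well-known theorem of Galvin, Jech and
Magidor \cite{GJM} and of Laver. We recall the argument.

\begin{proposition}\label{pr:levy}
If $\lambda>\kappa$ is measurable and $g$ is $\Col(\kappa^+,{<}\lambda)$-generic,
then the hypotheses of Theorem \ref{tm:cc} hold in $V[g]$.
\end{proposition}

\begin{proof}
In $V[g]$ we have $2^\kappa=\kappa^+$ and $\lambda=\kappa^{++}$. Let $j:V\to M$
be the ultrapower embedding given by a normal measure on $\lambda$, and put
$\mc R=\Col(\kappa^+,[\lambda,j(\lambda)))$. If $k$ is $\mc R$-generic over
$V[g]$, then $j$ extends to $j^+:V[g]\to M[g\times k]$ with $j^+(g)=g\times k$.
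Working in $V[g]$, for $A\subs\lambda$ let $\|A\|$ be the Boolean value of
``$\lambda\in j^+(A)$'' in the completion of the separative poset $\mc R$. Put
$$\mc Q=\{T\subs S:\|T\|\in\mc R\}.$$
Since $\cf(\lambda)=\kappa^+$ in $M[g\times k]$, we have $\|S\|=1$, so
$S\in\mc Q$. Bounded sets have value $0$. The map $A\mapsto\|A\|$ preserves
intersections of at most $\kappa$ sets, and the union of a decreasing sequence
of conditions of length less than $\kappa^+$ is its infimum. This gives (Q1).

Let $T$ and $f$ be as in (Q2). Choose $r\in\mc R$ below $\|T\|$ and
$\alpha<\lambda$ such that $r$ forces $j^+(f)(\lambda)=\alpha$. Write
$r=j(F)(\lambda)$, and let
$T'=\{\eta\in T:F(\eta)\in g\text{ and }f(\eta)=\alpha\}$. Then $\|T'\|=r$, so
$T'\in\mc Q$.
\end{proof}

To obtain Theorem \ref{tm:ma}, start from a model of GCH with a measurable
cardinal, apply Proposition \ref{pr:levy} with $\kappa=\omega$, and force MA and
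the desired regular value of $2^\omega$ by the usual c.c.c.\ iteration. By
Theorem \ref{tm:cc}, the resulting model has no thin-very tall space. For
general $\kappa$ we see that, granting a measurable cardinal above $\kappa$, GCH
does not suffice to push any $\kappa^+$-c.c.\ construction of a space of width
$\kappa$ to height $\kappa^{++}$.

Finally, the countability of the levels is essential in Theorems \ref{tm:pfa}
and \ref{tm:ma}.

\begin{proposition}\label{pr:wide}
$\mathrm{MA}_{\omega_1}$ implies that
$\conseq{\omega_1}{\omega_2}\in\mc C(\omega_2)$.
\end{proposition}

Theorem \ref{tm:mrp}, Theorem \ref{tm:cc} and Proposition \ref{pr:wide} are
proved in Sections \ref{sc:mrp}, \ref{sc:cc} and \ref{sc:wide}, respectively.

\section{Proof of Theorem \ref{tm:mrp}}\label{sc:mrp}

\subsection*{Bridges}
This subsection is in ZFC, and it will be used again in Section \ref{sc:cc}.
Let $X$ be a $(\kappa,\lambda)$-narrow LCS space, as witnessed by
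$\seq{\delta_\alpha:\alpha<\lambda}$. Put
$$L_\alpha=\lev{\delta_\alpha}X\quad\text{and}\quad
L=\bigcup\{L_\alpha:\alpha<\lambda\}.$$
For $x\in L_\alpha$ write $\pi(x)=\alpha$, and fix a compact open set
$U(x)\subs X$ with
$$U(x)\setm\lev{<\delta_\alpha}X=\{x\}.$$

\begin{lemma}\label{lm:basic}
Let $x,z\in L$.
\begin{enumerate}[(a)]
\item If $\alpha\le\pi(x)$, then every neighbourhood of $x$ meets $L_\alpha$.
\item If $\gamma\le\pi(z)$, then $z$ belongs to the closure of
$U(z)\cap L_\gamma$, and all other points of this closure lie on lower levels.
\item If $\pi(x)$ is a limit ordinal, then there is $\varepsilon<\pi(x)$ such
that for every $a\in U(x)\cap L$ with $\pi(a)>\varepsilon$ we have
$$a\in U(z)\iff x\in U(z).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The isolated points of the scattered space $X\setm\lev{<\delta_\alpha}X$ are
dense in it. This is (a). Part (b) follows from (a), because $U(z)$ is clopen.

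For (c), let $K=U(x)\setm U(z)$ if $x\in U(z)$, and let $K=U(x)\cap U(z)$
otherwise. (This is the operation $*$ of \cite{JS}.) The set $K$ is compact and
$x\notin K$. Since the sequence of the $\delta_\alpha$ is continuous, $K$ is
covered by the increasing open sets $\lev{<\delta_\varepsilon}X$,
$\varepsilon<\pi(x)$. So it is contained in one of them.
\end{proof}

We write $e(x,z)$ for the least $\varepsilon$ as in Lemma \ref{lm:basic}(c).

\begin{definition}\label{df:bridge}
Let $\gamma<\lambda$ be a limit ordinal and let $y,y'\in L_\gamma$. A pair
$\seq{\alpha,\beta}$ is a \emph{bridge between $y$ and $y'$} iff
$\alpha<\beta<\gamma$, $\beta$ is a limit ordinal, and for some $x\in L_\beta$
the set $U(x)\cap L_\alpha$ meets both $U(y)$ and $U(y')$.
\end{definition}

\begin{lemma}\label{lm:bridge}
Let $\seq{\alpha,\beta}$ be a bridge between $y$ and $y'$, and let $z\in L$.
Assume that $e(y,z)<\alpha$, $e(y',z)<\alpha$, and $e(x,z)<\alpha$ for all
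$x\in L_\beta$. Then $y\in U(z)$ iff $y'\in U(z)$.
\end{lemma}

\begin{proof}
Pick $x\in L_\beta$ and $a,a'\in U(x)\cap L_\alpha$ with $a\in U(y)$ and
$a'\in U(y')$. By Lemma \ref{lm:basic}(c), $U(z)$ does not separate any two
consecutive terms of the sequence $y,a,x,a',y'$.
\end{proof}

\subsection*{Set mapping reflection}
For a finite set $u$ and $N\in[\omega_2]^\omega$ let
$$[u,N]=\{N'\in[\omega_2]^\omega:u\subs N'\subs N\}.$$
These sets form a base of the \emph{Ellentuck topology} on $[\omega_2]^\omega$.
Let $\theta$ be a large regular cardinal and let $M\prec H(\theta)$ be countable.
A set $\Sigma\subs[\omega_2]^\omega$ is \emph{$M$-stationary} iff
$\Sigma\cap E\cap M\ne\emptyset$ for every club $E\subs[\omega_2]^\omega$ with
$E\in M$. We need the following instance of MRP.

\begin{mtheorem}[\cite{Mo}]
Assume PFA, or just MRP. Let $\Sigma$ be a function defined on a club of
countable elementary submodels of $H(\theta)$ such that each $\Sigma(M)$ is an
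open and $M$-stationary subset of $[\omega_2]^\omega$. Then there is a
continuous $\in$-chain $\seq{M_\nu:\nu<\omega_1}$ in the domain of $\Sigma$ such
that for every limit ordinal $0<\nu<\omega_1$ we have
$M_\xi\cap\omega_2\in\Sigma(M_\nu)$ for all large enough $\xi<\nu$.
\end{mtheorem}

From now on assume that MRP holds and that $X$ is $(\omega,\omega_2)$-narrow.
We use the notation introduced above. The plan is to attach to each countable
model $M$ a relation on the level $L_{\sup(M\cap\omega_2)}$. For a suitable
model $M$ of a reflecting chain and a point $z$ lying above the whole chain, the
trace of $U(z)$ on that level will be a class of this relation. Then $z$ is
definable inside the chain, which is absurd.

\subsection*{The set mapping}
Fix a well-ordering $\lhd$ of $H(\theta)$. Let $\mc D$ be the club of all
countable $M\prec\seq{H(\theta),\in,\lhd}$ which contain $X$,
$\seq{\delta_\alpha:\alpha<\omega_2}$ and the function $U$.

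Let $M\in\mc D$ and $\gamma=\sup(M\cap\omega_2)$. A \emph{requirement for $M$}
is a triple $r=\seq{y,y',\sigma}$, where $y,y'\in L_\gamma$ and
$\sigma\in M\cap\omega_2$. There are only countably many requirements for $M$.
A set $N\in[\omega_2]^\omega$ \emph{meets} $r$ iff there is a bridge
$\seq{\alpha,\beta}$ between $y$ and $y'$ such that
$$\sigma<\alpha\quad\text{and}\quad\beta=\min(N\setm\alpha).$$
For a finite set $R$ of requirements let
$$O(R)=\{N\in[\omega_2]^\omega:N\text{ meets every }r\in R\}.$$

\begin{claim}\label{cl:open}
$O(R)$ is open. Moreover, if $N\in O(R)$ is an initial segment of
$N'\in[\omega_2]^\omega$, then $N'\in O(R)$.
\end{claim}

\begin{proof}
If $\beta=\min(N\setm\alpha)$, then $\beta=\min(N'\setm\alpha)$ whenever
$N'\in[\{\beta\},N]$, and also whenever $N$ is an initial segment of $N'$.
\end{proof}

Call a set of requirements for $M$ \emph{consistent} iff $O(R)$ is
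$M$-stationary for each of its finite subsets $R$. The empty set is consistent,
and consistency is a property of finite character. Let $R_M$ be the
$\lhd$-least maximal consistent set of requirements for $M$. Note that $R_M$ is
definable in $\seq{H(\theta),\in,\lhd}$ from $M$ and the parameters listed in
the definition of $\mc D$.

Write $R_M$ as the union of a non-decreasing sequence $\seq{R^k:k<\omega}$ of
finite sets. Let $\{E^k:k<\omega\}$ enumerate the clubs of $[\omega_2]^\omega$
which belong to $M$. For each $k<\omega$ pick $N^k\in O(R^k)\cap E^k\cap M$, and
put
$$\Sigma(M)=\bigcup\{O(R^k)\cap[\emptyset,N^k]:k<\omega\}.$$
This set is open by Claim \ref{cl:open}. It is $M$-stationary because it
contains every $N^k$.

\subsection*{The reflecting chain}
Let $\seq{M_\nu:\nu<\omega_1}$ be the chain given by Moore's Theorem, and write
$N_\nu=M_\nu\cap\omega_2$.

\begin{claim}\label{cl:eventually}
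If $0<\nu<\omega_1$ is a limit ordinal and $R\subs R_{M_\nu}$ is finite, then
$N_\xi\in O(R)$ for all large enough $\xi<\nu$.
\end{claim}

\begin{proof}
Let $R^k$ and $N^k$ be the sets used to define $\Sigma(M_\nu)$. Fix $m$ with
$R\subs R^m$. The set $\bigcup_{k<m}N^k$ is a countable element of $M_\nu$, so
it omits some ordinal in $N_\nu$. Hence for all large enough $\xi<\nu$ we have
$N_\xi\in\Sigma(M_\nu)$ and $N_\xi\not\subs N^k$ for every $k<m$. For such $\xi$
there is $k\ge m$ with $N_\xi\in O(R^k)\subs O(R)$.
\end{proof}

The union of the chain is an elementary submodel of size $\omega_1$ which
includes $\omega_1$. So
$$\eta=\bigcup\{N_\nu:\nu<\omega_1\}$$
is a limit ordinal below $\omega_2$. Fix $z\in L_\eta$.

For $F:[\omega_2]^{<\omega}\to\omega_2$ let $\cl_F(A)$ denote the closure of $A$
under $F$. Let $C$ be the set of all $\xi<\omega_1$ such that
\begin{enumerate}[(A)]
\item $e(x,z)\in N_\xi$ whenever $x\in L$ and $\pi(x)\in N_\xi$ is a limit
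ordinal;
\item $\cl_F(N_\xi\cup\{\eta\})\cap\eta=N_\xi$ for every
$F:[\omega_2]^{<\omega}\to\omega_2$ in $M_\xi$.
\end{enumerate}
For a given $\xi$ these conditions demand that countably many ordinals below
$\eta$ be in $N_\xi$, and each single demand involves only finitely many
elements of $M_\xi$. As the chain is continuous, $C$ is a club.

Fix a limit point $\nu>0$ of $C$, and put $M=M_\nu$ and $\gamma=\sup N_\nu$.
Then $\gamma<\eta$. For $y,y'\in L_\gamma$ write
$$y\sim y'\quad\text{iff}\quad
\seq{y,y',\sigma}\in R_M\text{ for every }\sigma\in N_\nu.$$

\begin{claim}\label{cl:sound}
If $y\sim y'$, then $y\in U(z)$ iff $y'\in U(z)$.
\end{claim}

\begin{proof}
Choose $\sigma\in N_\nu$ above $e(y,z)$ and $e(y',z)$. By Claim
\ref{cl:eventually} there is $\xi\in C\cap\nu$ such that $N_\xi$ meets
$\seq{y,y',\sigma}$. Let the bridge $\seq{\alpha,\beta}$ witness this. If
$x\in L_\beta$, then by (A) we have
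$$e(x,z)\in N_\xi\cap\beta\subs\alpha.$$
So Lemma \ref{lm:bridge} applies.
\end{proof}

\begin{claim}\label{cl:complete}
If $y,y'\in U(z)\cap L_\gamma$, then $y\sim y'$.
\end{claim}

\begin{proof}
Let $\sigma\in N_\nu$ and $r=\seq{y,y',\sigma}$. Since $R_M$ is maximal, it is
enough to show that $R_M\cup\{r\}$ is consistent. So let $R\subs R_M$ be finite
and let $E\in M$ be a club of $[\omega_2]^\omega$. We have to find a member of
$O(R\cup\{r\})\cap E\cap M$.

Choose $F:[\omega_2]^{<\omega}\to\omega_2$ in $M$ such that every countably
infinite set closed under $F$ is in $E$. By Claim \ref{cl:eventually} there is
$\xi\in C\cap\nu$ with $F\in M_\xi$ and $N_\xi\in O(R)$. As $N_\xi\in M$, we can
pick $\alpha\in N_\nu$ above $\sigma$ and $\sup N_\xi$. By Lemma
\ref{lm:basic}(a) there are points
$$a\in U(y)\cap U(z)\cap L_\alpha\quad\text{and}\quad
a'\in U(y')\cap U(z)\cap L_\alpha.$$
Since $L_\alpha$ is a countable element of $M$, we have $a,a'\in M$.

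Consider the following statement about $\beta$ and $x$:
\begin{equation}\tag{$\star$}\label{eq:star}
\begin{gathered}
\beta\text{ is a limit ordinal},\quad\alpha<\beta<\omega_2,\quad
x\in L_\beta,\quad a,a'\in U(x),\\
\text{and}\quad\cl_F(N_\xi\cup\{\beta\})\cap\beta=N_\xi.
\end{gathered}
\end{equation}
All its parameters are in $M$, and by (B) it is true for $\beta=\eta$ and $x=z$.
Hence \eqref{eq:star} holds for some $\beta,x\in M$. Then $\beta<\gamma$, and so
$\seq{\alpha,\beta}$ is a bridge between $y$ and $y'$.

Put $N=\cl_F(N_\xi\cup\{\beta\})$. Then $N\in E\cap M$. Since
$N\cap\beta=N_\xi\subs\alpha$, we have $\beta=\min(N\setm\alpha)$, so $N$ meets
$r$. Finally $N_\xi$ is an initial segment of $N$, and so $N\in O(R)$ by Claim
\ref{cl:open}.
\end{proof}

By Lemma \ref{lm:basic}(a) there is $y\in U(z)\cap L_\gamma$. Claims
\ref{cl:sound} and \ref{cl:complete} give
$$U(z)\cap L_\gamma=\{y'\in L_\gamma:y\sim y'\}.$$
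Since $M\in M_{\nu+1}$, the ordinal $\gamma$, the set $R_M$ and the relation
$\sim$ belong to $M_{\nu+1}$. Also $y\in M_{\nu+1}$, because $L_\gamma$ is
countable. Thus $U(z)\cap L_\gamma\in M_{\nu+1}$. By Lemma \ref{lm:basic}(b) the
point $z$ is definable from this set, and so
$\eta=\pi(z)\in N_{\nu+1}\subs\eta$. This contradiction proves Theorem
\ref{tm:mrp}.\qed

\section{Proof of Theorem \ref{tm:cc}}\label{sc:cc}

Write $\lambda=\kappa^{++}$, let $S$ be as in Definition \ref{df:family}, and
let $\mc Q$ be a closed normal family on $\lambda$. Suppose that the theorem
fails for $\mc P$. Working below a condition, we may assume that $\mc P$ forces
that $\dot X$ is a $(\kappa,\lambda)$-narrow LCS space. Replacing $\dot X$ by
the topological sum of $\kappa$ copies of it and renaming points, we may also
assume that
$$L_\alpha=\{\alpha\}\times\kappa\quad\text{for all }\alpha<\lambda.$$
Fix names for the functions $U$ and $e$ of Section \ref{sc:mrp}. Boolean values
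are computed in the completion of $\mc P$.

\subsection*{Securing bridges}
Let $\beta\in S$ and $\eta<\lambda$. Since $\cf(\beta)=\kappa^+$ and $\mc P$ is
$\kappa^+$-c.c., we can choose, in the ground model, an ordinal
$c(\beta,\eta)<\beta$ such that
$$\Vdash_{\mc P}\ e(x,z)\le c(\beta,\eta)\text{ for all }x\in L_\beta
\text{ and }z\in L_\eta.$$
We say that $T\in\mc Q$ \emph{secures} a pair $\seq{\alpha,\beta}$ iff
$\beta\in S$ and $c(\beta,\eta)<\alpha$ for every $\eta\in T$. Shrinking $T$
can only increase the set of secured pairs.

Let $\theta$ be a large regular cardinal. Using $2^\kappa=\kappa^+$, choose
elementary submodels $M_0\in M_1\in\dots$ of $H(\theta)$ of size $\kappa^+$ such
that each $M_n$ includes $\kappa^+$, is closed under $\kappa$-sequences, and
contains $\kappa$, $\mc Q$, $\mc P$, $c$ and the names fixed above. Put
$$\gamma_n=M_n\cap\lambda\quad\text{and}\quad
\gamma=\sup\{\gamma_n:n<\omega\}.$$
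Then $\gamma_0<\gamma_1<\dots<\gamma<\lambda$.

\begin{lemma}\label{lm:step}
Let $n<\omega$ and $T\in\mc Q\cap M_n$. There is $T'\in\mc Q\cap M_{n+1}$ with
$T'\subs T$ such that $\mc P$ forces the following: if $z\in L$,
$\gamma<\pi(z)\in T'$ and $y,y'\in U(z)\cap L_\gamma$, then $T'$ secures some
bridge $\seq{\alpha,\beta}$ between $y$ and $y'$ with $\alpha>\gamma_n$.
\end{lemma}

Before proving the lemma we derive the theorem from it. By Lemma \ref{lm:step}
we can choose a decreasing sequence of sets $T_n\in\mc Q\cap M_n$ such that
$T_{n+1}$ is obtained from $T_n$ as $T'$ is obtained from $T$. By (Q1) the set
$T_\omega=\bigcap_{n<\omega}T_n$ is unbounded in $\lambda$. Fix
$\eta<\eta'$ in $T_\omega$, both above $\gamma$.

Work in a generic extension by $\mc P$. Take $z'\in L_{\eta'}$ and, by Lemma
\ref{lm:basic}(a), a point $z\in U(z')\cap L_\eta$. Put
$$B=U(z')\cap L_\gamma.$$
Let $y,y'\in B$, and choose $n$ such that $\gamma_n$ is above $e(y,z)$ and
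$e(y',z)$. Since $\eta'\in T_{n+1}$, the set $T_{n+1}$ secures a bridge
$\seq{\alpha,\beta}$ between $y$ and $y'$ with $\alpha>\gamma_n$. Since
$\eta\in T_{n+1}$, we have $e(x,z)\le c(\beta,\eta)<\alpha$ for all
$x\in L_\beta$. So $y\in U(z)$ iff $y'\in U(z)$, by Lemma \ref{lm:bridge}.

Thus $B$ is either contained in $U(z)$ or disjoint from it. The set
$U(z)\cap U(z')$ is a neighbourhood of $z$, so it meets $L_\gamma$. Therefore
$B\subs U(z)$. By Lemma \ref{lm:basic}(b) we get $z'\in\overline B\subs U(z)$,
which is impossible because $\pi(z')>\pi(z)$.

So it only remains to prove the lemma.

\begin{proof}[Proof of Lemma \ref{lm:step}]
Write $\mc Q'=\mc Q\cap M_{n+1}$. Since $M_{n+1}$ is closed under
$\kappa$-sequences, $\mc Q'$ satisfies (Q1). For $Z\in\mc Q$ and
$y,y'\in L_\gamma$ let $b(Z,y,y')$ be the Boolean value of the statement
\begin{center}
``$Z$ secures some bridge $\seq{\alpha,\beta}$ between $y$ and $y'$ with
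$\alpha>\gamma_n$''.
\end{center}
If $Z'\subs Z$, then $b(Z',y,y')\ge b(Z,y,y')$.

\begin{claim}\label{cl:stable}
There is $T^*\in\mc Q'$ with $T^*\subs T$ such that $b(Z,y,y')=b(T^*,y,y')$ for
all $y,y'\in L_\gamma$ and all $Z\in\mc Q'$ with $Z\subs T^*$.
\end{claim}

\begin{proof}
Otherwise, using (Q1) at limit steps, we find a decreasing sequence
$\seq{Z^i:i<\kappa^+}$ in $\mc Q'$ and points $y_i,y_i'\in L_\gamma$ such that
$$b(Z^{i+1},y_i,y'_i)>b(Z^i,y_i,y'_i)\quad\text{for all }i<\kappa^+.$$
As $|L_\gamma|=\kappa$, one pair $\seq{y,y'}$ occurs for $\kappa^+$ many $i$.
For these $i$ the differences $b(Z^{i+1},y,y')-b(Z^i,y,y')$ form an antichain of
size $\kappa^+$, a contradiction.
\end{proof}

By (Q2), for each $\beta\in S$ there is $Z_\beta\in\mc Q$ with
$Z_\beta\subs T^*$ on which the function $c(\beta,\cdot)$ is constant. Call its
value $h(\beta)$, so that $h(\beta)<\beta$. By elementarity we may take the
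sequence $\seq{Z_\beta:\beta\in S}$, and hence $h$, in $M_{n+1}$. Applying (Q2)
once more, we find $T'\in\mc Q'$ with $T'\subs T^*$ on which $h$ is constant.
Its value there is below $\gamma_{n+1}$. Fix $\alpha<\gamma_{n+1}$ which is
larger than this value and larger than $\gamma_n$.

We show that $T'$ is as required. Let $G$ be generic, and in $V[G]$ suppose that
$z\in L$, $\gamma<\pi(z)\in T'$ and $y,y'\in U(z)\cap L_\gamma$. Pick
$$a\in U(y)\cap U(z)\cap L_\alpha\quad\text{and}\quad
a'\in U(y')\cap U(z)\cap L_\alpha.$$
Let $\beta$ be the least element of $T'$ above $\alpha$ such that
$a,a'\in U(x)$ for some $x\in L_\beta$. It exists, because $\pi(z)$ has this
property.

We have $a,a'\in\{\alpha\}\times\kappa\subs M_{n+1}$. So the set of ordinals
which some condition forces to satisfy the above definition of $\beta$, for
these particular $a$ and $a'$, is an element of $M_{n+1}$. By the
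$\kappa^+$-c.c.\ it has size at most $\kappa$, and so it is a subset of
$M_{n+1}$. Hence $\beta\in M_{n+1}$.

It follows that $\beta<\gamma$, so $\seq{\alpha,\beta}$ is a bridge between $y$
and $y'$. It also follows that $Z_\beta\in\mc Q'$. Since $\beta\in T'$, we have
$h(\beta)<\alpha$, that is, $Z_\beta$ secures $\seq{\alpha,\beta}$. Thus
$b(Z_\beta,y,y')\in G$. But by Claim \ref{cl:stable},
$$b(Z_\beta,y,y')=b(T^*,y,y')=b(T',y,y').$$
So $b(T',y,y')\in G$, as required.
\end{proof}

This completes the proof of Theorem \ref{tm:cc}.

\section{Proof of Proposition \ref{pr:wide}}\label{sc:wide}

The proposition follows from the two lemmas below. The first one is known (see
Wage \cite{W}), and we include a proof for completeness.

\begin{lemma}\label{lm:wage}
Under $\mathrm{MA}_{\omega_1}$ there is a family
$\{A_\gamma:\gamma<\omega_2\}$ of uncountable subsets of $\omega_1$ with pairwise
finite intersections.
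\end{lemma}

\begin{proof}
In ZFC there are uncountable sets $B_\gamma\subs\omega_1$, for
$\gamma<\omega_2$, with pairwise countable intersections. We choose
$A_\gamma\subs B_\gamma$ by recursion. At step $\gamma$ consider the poset of
pairs $\seq{u,F}\in[B_\gamma]^{<\omega}\times[\gamma]^{<\omega}$, where
$\seq{u',F'}\le\seq{u,F}$ iff $u\subs u'$, $F\subs F'$ and
$(u'\setm u)\cap A_\beta=\emptyset$ for all $\beta\in F$. Each
$A_\beta\cap B_\gamma$ is countable, so any condition can be extended by
arbitrarily large elements of $B_\gamma$. Hence a filter meeting $\omega_1$
suitable dense sets gives $A_\gamma$. It remains to check the c.c.c.

Suppose that $\seq{u\cup u_\xi,F\cup F_\xi}$, for $\xi<\omega_1$, are pairwise
incompatible. By the $\Delta$-system lemma we may assume that the $u_\xi$ are
pairwise disjoint and of the same size, and that the $F_\xi$ are pairwise
disjoint. Thinning out, we may assume that $u_\zeta\cap A_\beta=\emptyset$
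whenever $\beta\in F\cup\bigcup_{\xi<\zeta}F_\xi$. Then for $\xi<\zeta$
incompatibility means that $u_\xi$ meets $A_\beta$ for some $\beta\in F_\zeta$.

Let $\mc U$ be a non-principal ultrafilter on $\omega$. For each
$\zeta\ge\omega$ there are $k_\zeta$ and $\beta_\zeta\in F_\zeta$ such that the
$k_\zeta$-th element of $u_n$ is in $A_{\beta_\zeta}$ for $\mc U$-almost all
$n$. If $\zeta\ne\zeta'$ and $k_\zeta=k_{\zeta'}$, then
$A_{\beta_\zeta}\cap A_{\beta_{\zeta'}}$ is infinite, a contradiction.
\end{proof}

\begin{lemma}\label{lm:labels}
Let $\kappa$ be an infinite cardinal. If there is a family
$\{A_\gamma:\gamma<\kappa^+\}\subs[\kappa]^\kappa$ with pairwise finite
intersections, then $\conseq\kappa{\kappa^+}\in\mc C(\kappa^+)$.
\end{lemma}

\begin{proof}
Replace $A_0$ by $\emptyset$. For $0<\gamma<\kappa^+$ fix
$\varphi_\gamma:A_\gamma\to\gamma$ which takes every value below $\gamma$
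infinitely often. Let $X=\kappa^+\times{}^{<\omega}\kappa$. For
$x=\seq{\gamma,s}\in X$ and $i\in A_\gamma$ put
$x^i=\seq{\varphi_\gamma(i),s^\frown i}$. By recursion on $\gamma$ define
$$U(x)=\{x\}\cup\bigcup\{U(x^i):i\in A_\gamma\}.$$
The second coordinate of every point of $U(x)$ extends $s$, so the sets $U(x^i)$
are pairwise disjoint. Also, $w\in U(x)$ implies $U(w)\subs U(x)$.

We claim that for $x=\seq{\gamma,s}$ and $y=\seq{\beta,t}$ the set
$U(x)\cap U(y)$ is a finite union of sets of the form $U(w)$. We use induction
on $\seq{\gamma,\beta}$ in the coordinatewise order, and we may assume that
$x\ne y$. If $s$ and $t$ are incomparable, the intersection is empty. If
$s^\frown i\subs t$, then it equals $U(x^i)\cap U(y)$ when $i\in A_\gamma$, and
it is empty otherwise. The case where $s$ properly extends $t$ is symmetric.
Finally, if $s=t$, then $\gamma\ne\beta$ and
$$U(x)\cap U(y)=\bigcup\{U(x^i)\cap U(y^i):i\in A_\gamma\cap A_\beta\},$$
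which is a finite union. This proves the claim.

Give $X$ the topology generated by the sets $U(x)$ and their complements. It is
Hausdorff. If $x\in U(y)$, then $U(x)\subs U(y)$. If $x\notin U(y)$, then by the
claim $U(x)\cap U(y)$ is covered by finitely many of the sets $U(x^i)$. Hence
the sets
$$U(x)\setm\bigcup\{U(x^i):i\in F\},\qquad F\in[A_\gamma]^{<\omega},$$
form a neighbourhood base at $x=\seq{\gamma,s}$. By induction on $\gamma$ it
follows that $U(x)$ is compact. Each of these neighbourhoods contains points
with any prescribed first coordinate below $\gamma$, and $x$ is its only point
with first coordinate at least $\gamma$. Therefore $X$ is an LCS space with
$\lev\gamma X=\{\gamma\}\times{}^{<\omega}\kappa$ for all $\gamma<\kappa^+$.
\end{proof}

\end{document}
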